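# LOGARITHMIC SOBOLEV INEQUALITIES FOR FREE PRODUCTS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the logarithmic Sobolev constant of a free product of symmetric Markov semigroups on tracial von Neumann algebras equals the supremum of the constants of its factors. The factors are arbitrary and may be noncommutative or infinite in number. Equivalently, hypercontractivity along Gross' curve passes to free products with no loss of time. The proof uses an Itô formula for the entropy, in which one factor enters through finite rank jumps, and a form estimate for logarithms which draws on hypercontractivity and on the spectral gap simultaneously.

## 1. Introduction

In this paper we prove the free counterpart of Gross' tensorization theorem. Let $e^{-tL}$ be a symmetric Markov semigroup on a tracial von Neumann algebra, and let $c(L)$ be the best constant in the logarithmic Sobolev inequality
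$$\tau(x^2\log x^2)-\|x\|_2^2\log\|x\|_2^2\le c\,\langle x,Lx\rangle,\qquad x\ge0 .$$
Gross [G1] showed that the constant of a product of classical probability spaces is the largest constant of the factors. We show that free products obey the same rule:
$$c\big(\ast_{i}L_i\big)=\sup_i c(L_i).$$
No assumption on the algebras, on curvature, or on the spectral gaps is made.

The classical proof freezes all variables but one. As pointed out in [JPPPR], this induction has no evident analogue in a free product. Instead, we switch on one factor $B$ of $A*B$ gradually, by letting it act on an event of probability $t$. The derivative of the entropy in $t$ turns out to be the trace of a finite rank perturbation. Its vacuum entry reproduces the inequality for $B$. The other entries come from words of length at least two, and we show that the energy of these words pays for them.

The last step is quantitative, since the inequalities in both factors may be equalities and there is little room for words of length two. All constants are therefore explicit. They are verified by elementary inequalities and by one table of values of an elementary function.

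Sharp results for free products have so far concerned particular factors. Building on Carlen and Lieb [C-L], Biane [Bi] treated the free Ornstein–Uhlenbeck semigroup. The closest earlier work is that of Junge, Palazuelos, Parcet, Perrin and Ricard [JPPPR], who proved the above formula for Ornstein–Uhlenbeck semigroups on Clifford and $q$-Gaussian factors by means of spin models. For free groups, partial results were obtained in [JPPP] and [R-X2], and the sharp inequality by Yao [Y1]. For other recent sharp inequalities, see [Wu] and [Y2], and for the difficulties with tensor products of matrix algebras, see [DGOYZ]. To our knowledge, the general formula was not known even for commutative factors.

Several of our tools come from elsewhere. The derivative of a free product trace is described by infinitesimal freeness ([B-S], [F-N]), whose relation to finite rank perturbations appears in [Sh] and [C-H-S]. Words are split into creation, multiplication and annihilation parts as in [R-X1]. Logarithms are estimated by differentiating the three lines theorem, as in [S-B-T].

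## 2. Definitions and notation

*Markov semigroups*

All algebras $N$ carry a faithful normal tracial state $\tau$. By $P$ we denote the projection of $L^2(N)$ onto the *centered* vectors, i.e. those orthogonal to $1$. A *symmetric Markov semigroup* is a weak\*-continuous semigroup of normal unital completely positive maps which are self-adjoint on $L^2(N)$.

Put $\Phi(u)=u^2\log u$ and $H=cL/2$. The logarithmic Sobolev inequality becomes
$$\tau\Phi(x)-\Phi(\|x\|_2)\le\langle x,Hx\rangle \tag{2.1}$$
for positive $x\in\mathcal D(N):=N\cap{\rm Dom}\,H^{1/2}$. Inequalities involving $H$ are understood in the sense of forms. We use the following known facts.

(F1) $\mathcal D(N)$ is a \*-algebra and a form core. If $x=x^*$ and $\varphi$ is real and 1-Lipschitz, then $\langle\varphi(x),H\varphi(x)\rangle\le\langle x,Hx\rangle$ [Da-Li].

(F2) Inequality (2.1) holds if and only if $e^{-tH}:L^{p_1}\to L^{p_2}$ is a contraction whenever $1<p_1\le p_2<\infty$ and $e^{2t}\ge(p_2-1)/(p_1-1)$. See [G1], [G2], [O-Z], and [R-X2, Remark 9] for the passage from positive to arbitrary elements.

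(F3) Inequality (2.1) implies $H\ge1$ on centered vectors, by expansion at $x=1$.

*Free products*

A *word* in $\ast_iN_i$ is a product of centered *letters* from the algebras $\mathcal D(N_i)$, with neighboring letters from different factors. Linear combinations of words and of $1$ are called *polynomials*. They form a \*-algebra.

Trace preserving unital completely positive maps have a free product with the same properties, which acts letter by letter [Bl-Dy]. This defines the free product semigroup. Its generator $\ast_iL_i$ acts on a word as the sum of the generators of the letters, and the polynomials are a form core for it.

*Matrices over a factor*

For Hilbert spaces $K_1,K_2$ we view $K_1\otimes L^2(N)\otimes K_2$ as a space of rectangular matrices, with norms defined by $\tau\otimes{\rm Tr}$. The algebra $N\bar\otimes\mathcal B(K_1)$ acts on it from the left and $N\bar\otimes\mathcal B(K_2)$ from the right. When necessary, these actions are marked by superscripts $L$ and $R$. Let
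$$\omega(\alpha)=\log\frac{2+\alpha}{2-\alpha}.$$

**Lemma 2.1.** *Assume (2.1) and let $0\le\alpha\le1$. Left or right multiplication by a positive $w$ satisfies $w^\alpha\le\|w\|_2^\alpha e^{\omega(\alpha)H}$. In particular, $w\le\|w\|_2\,3^H$, and this also holds for self-adjoint $w$.*

*Proof.* Let $n=4/(2-\alpha)$. As in [Wa], two applications of the triangle inequality in $L^{n/2}$ give $\|g\|_n^2\le\sum_{i,j}\|g_{ij}\|_n^2$. By (F2), this is at most $\langle g,e^{\omega(\alpha)H}g\rangle$. Now use Hölder's inequality. $\square$

Finally, $I$ denotes the identric mean,
$$\log I(u,v)=\int_0^1\log(\theta u+(1-\theta)v)\,d\theta .$$
It is concave and homogeneous, and $I(0,v)=v/e$. Its tangent planes at $(1,1)$ and $(1,8)$ give
$$I(u,v)\le\tfrac12(u+v),\qquad I(u,v)\le0.8u+0.4v. \tag{2.2}$$

## 3. An Itô formula for the entropy

From now until Theorem 7.2, we consider $A*B$, where both factors satisfy (2.1). We fix a positive invertible polynomial
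$$x=x_0+b+\eta,$$
where $x_0\in A$, $b\in B$ is centered, and $\eta$ is a sum of words of length at least two.

Let $V_0=\mathbf C\Omega$, and let the *level* $V_j$ be the closed span of words of length $j$ whose last letter is in $A$. Their letters are numbered $1,\dots,j$ from the right. In $V_j\otimes L^2(B)$, the last factor is called *letter* $0$. We put $V=\bigoplus_{j\le n_0}V_j$, where $n_0$ exceeds the length of $x$.

**Definition 3.1.** Let $0<t<1$, and let $y=y_1\cdots y_n$ be a word with $\nu$ letters from $B$. We associate with $y$ the following terms.

(a) The operator of creation of $y$, and the operator of annihilation by $y$ (the adjoint of the creation of $y^*$). Each has the factor $t^{\nu/2}$.

(b) For each $i$, the operator which annihilates by $y_{i+1}\cdots y_n$, multiplies the next letter by $y_i$, and then creates $y_1\cdots y_{i-1}$. Its factor is $t^{\nu/2}$ if $y_i\in A$, and $t^{(\nu-1)/2}$ if $y_i\in B$. The multiplied letter is centered by $P$ unless it is letter $0$.

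A term is zero if the types of the letters do not match. Letter $0$ is never created or annihilated. Summing over the words of $x$, let $\Delta_t\in B\otimes\mathcal B(V)$ be the sum of the terms which multiply letter $0$. Let $X_t\in\mathcal B(V)$ be $\tau(x)$ plus the remaining terms, compressed to $V$.

Thus $\Delta_t$ is a finite self-adjoint matrix with centered entries, and its $(0,0)$ entry is $b$. Each block
$$\Delta_{jk}\in V_j\otimes L^2(B)\otimes\overline V_k$$
is, as a tensor, $t^{(\nu-1)/2}$ times a homogeneous component of $x$ of length $j+k+1$. A component with $\nu$ letters from $B$ occurs in exactly $\nu$ blocks.

For $X$ and $X+\Delta$ positive and invertible, put
$$\mathcal J(X,\Delta)=\int_0^1(\tau\otimes{\rm Tr})\big(\Phi'(X+\theta\Delta)\Delta\big)\,d\theta .$$
In finite dimensions this equals $(\tau\otimes{\rm Tr})(\Phi(X+\Delta)-\Phi(X))$.

**Theorem 3.2.** *There are Hilbert spaces $\widetilde V_t\supset V$ and bounded operators $\widetilde X_t$ on them, with compressions $X_t$ to $V$, such that $\widetilde X_t$ and $\widetilde X_t+\Delta_t$ are positive and invertible, and*
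$$\tau\Phi(x)=\tau\Phi(x_0)+\int_0^1\mathcal J(\widetilde X_t,\Delta_t)\,dt .$$

*Proof.* Give $\widehat B=B\oplus\mathbf C$ the trace $\tau_t(y\oplus\lambda)=t\tau(y)+(1-t)\lambda$, with derivative $\dot\tau$. The free product trace on $A*\widehat B$ is also denoted by $\tau_t$.

Let $\widehat x$ be obtained from $x$ by replacing each letter $y\in B$ by $y\oplus0$. This is the image of $x$ under the free product of ${\rm id}_A$ and $y\mapsto y\oplus\tau(y)$. Hence its spectrum lies in a compact subinterval of $(0,\infty)$ independent of $t$.

We have $L^2(A*\widehat B,\tau_t)=\widetilde V_t\otimes L^2(\widehat B)$, where $\widetilde V_t$ is spanned by $\Omega$ and the words ending in $A$. Consider left multiplication by a word $y_1\cdots y_n$ centered for $\tau_t$. Since there are only two factors, an annihilation which does not exhaust the word is followed by another annihilation or by a multiplication. Therefore only terms of types (a) and (b) occur, and the operator has the form
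$$T\otimes1+\sum_{y_i\in\widehat B}|y_1\cdots y_{i-1}\rangle\langle(y_{i+1}\cdots y_n)^*|\otimes y_i. \tag{3.1}$$

On the other hand, differentiating $\tau_{t'}\big(\prod_i(y_i-\tau_{t'}(y_i))\big)=0$ at $t'=t$ gives
$$\frac{d}{dt'}\Big|_{t'=t}\tau_{t'}(y_1\cdots y_n)=\sum_{y_i\in\widehat B}\dot\tau(y_i)\,\tau_t(y_1\cdots y_{i-1}y_{i+1}\cdots y_n).$$
This is ${\rm Tr}\otimes\dot\tau$ applied to the finite rank part of (3.1). The value does not depend on the choice of that part, because $\dot\tau(1)=0$. By linearity, the same rule holds on the whole algebraic free product.

Embed $V$ in $\widetilde V_t$ by sending each letter $y\in B$ to $t^{-1/2}(y\oplus0)$. Then $\widehat x$ acts as $(\widetilde X_t+\Delta_t)\oplus\widetilde X_t$, and $\widetilde X_t$ has compression $X_t$. For a polynomial function $\varphi$ we obtain
$$\frac d{dt}\tau_t\varphi(\widehat x)=(\tau\otimes{\rm Tr})\big(\varphi(\widetilde X_t+\Delta_t)-\varphi(\widetilde X_t)\big)=\int_0^1(\tau\otimes{\rm Tr})\big(\varphi'(\widetilde X_t+\theta\Delta_t)\Delta_t\big)d\theta .$$
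The values of $\tau_t\varphi(\widehat x)$ at $t=0$ and $t=1$ are $\tau\varphi(x_0)$ and $\tau\varphi(x)$. Since $\sup_t\|\Delta_t\|_1<\infty$, we may integrate and let $\varphi\to\Phi$ in $C^1$. $\square$

## 4. Separation of the vacuum

**Proposition 4.1.** *Suppose that $X_t\le Z=\mu\oplus Z'$ on $V=\mathbf C\Omega\oplus V'$, where $Z$ is bounded. Write*
$$\Delta_t=\begin{pmatrix}b&g^*\\ g&D\end{pmatrix},\qquad f=\mu+b,\qquad W=Z'+D .$$
*Then $f$ and $W$ are positive and invertible, and*
$$\mathcal J(\widetilde X_t,\Delta_t)\le\tau\Phi(f)-\Phi(\mu)+2\Big\langle g,\big(\tfrac32+\log I(f^R,W^L)\big)g\Big\rangle+\Big\langle D,\Big(\tfrac32+\log\frac{W^L+2Z'^R}3\Big)D\Big\rangle .$$

*Proof.* Positivity follows from $Z+\Delta_t\ge X_t+\Delta_t$. Since $\Delta=\Delta_t$ is a finite matrix, both sides are limits of the corresponding expressions for finite dimensional compressions. We may thus assume that $\widetilde V_t$ is finite dimensional.

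Two differentiations show that
$$\Phi(v)=\frac{v^2}2+\int_0^\infty\Big(2u\log\big(1+\tfrac vu\big)-2v+\frac{v^2}{1+u}\Big)du .$$
As $\Delta$ is centered, it follows that
$$\mathcal J(X,\Delta)=\tfrac12\|\Delta\|_2^2+\int_0^\infty\Big(\frac{\|\Delta\|_2^2}{1+u}+2u\,(\tau\otimes{\rm Tr})\big(\log(X+\Delta+u)-\log(X+u)\big)\Big)du. \tag{4.1}$$
This expression increases with $X$. Indeed, the operator Jensen inequality gives $(\tau\otimes{\rm id})\big((X+\Delta+u)^{-1}\big)\ge(X+u)^{-1}$. For each $\varepsilon>0$ we have $\widetilde X_t\le(Z+\varepsilon)\oplus\lambda$ on $V\oplus V^\perp$ if $\lambda$ is large. Hence $\mathcal J(\widetilde X_t,\Delta)\le\mathcal J(Z,\Delta)$.

By multiplicativity of the Fuglede–Kadison determinant,
$$(\tau\otimes{\rm Tr})\log(Z+\Delta+u)=(\tau\otimes{\rm Tr})\log(W+u)+\tau\log\big(f+u-g^*(W+u)^{-1}g\big).$$
By concavity, the last term is at most $\tau\log(f+u)-\langle g,(W+u)^{-1}g(f+u)^{-1}\rangle$. Substitute this in (4.1) and use
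$$\int_0^\infty\Big(\frac1{1+u}-\frac u{(v+u)(v'+u)}\Big)du=1+\log I(v,v').$$
We obtain the asserted bound with $\mathcal J(Z',D)$ in place of its last term.

Since $D$ is centered, the spectral theorem gives $\mathcal J(Z',D)=\langle D,\Psi(W^L,Z'^R)D\rangle$, where
$$\Psi(v,v')=\frac{\Phi(v)-\Phi(v')-\Phi'(v')(v-v')}{(v-v')^2}=\frac32+2\int_0^1(1-\theta)\log(\theta v+(1-\theta)v')\,d\theta .$$
By Jensen's inequality, $\Psi(v,v')\le\frac32+\log\frac{v+2v'}3$. $\square$

## 5. Form estimates for logarithms

The bound $w\le\|w\|_23^H$ is efficient at low energies. It fails for our purpose at high energies, since $\log3>1$. To correct this, we combine the exponents of Lemma 2.1 by means of the function
$$G_d(H)=\Big(\int_0^{2/3}d^{-\alpha}e^{-\omega(\alpha)H}d\alpha+\frac{2}{3d}\,3^{-H}\Big)^{-1},\qquad G_0=0 .$$

**Lemma 5.1.** *Let $N$ satisfy (2.1) and let $C\in\mathcal B(K_1)$, with $C\ge U>0$. Let $T$ be a bounded positive operator on $K_1\otimes L^2(N)\otimes K_2$ such that $\langle g,Tg\rangle\le\delta\|g\|_4^2$. Then*
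$$\log(C+T)\le\log C+G_{\delta/U}(H). \tag{5.1}$$
*If $T$ is left multiplication by a positive element of $L^2$-norm at most $\delta$, then on centered vectors*
$$\log(C+PTP)\le\log(C+\delta)+G_{\delta/U}(H). \tag{5.2}$$

*Proof.* We first show that
$$Q(w):=\int_0^{2/3}w^{-\alpha}d\alpha+\frac2{3w}\le\frac1{\log(1+w)},\qquad w>0. \tag{5.3}$$
From $w^{-\alpha}\le1-\alpha+\alpha/w$ we get $Q(w)\le\frac49+\frac8{9w}$. The function $1/\log(1+w)-8/(9w)$ decreases, and exceeds $0.446$ at $w=2.4$. This proves (5.3) for $w\le2.4$.

For $w=e^y\ge2.4$, the bound $\log(1+w)\le y+1/w$ reduces (5.3) to
$$\int_0^{2/3}e^{-\alpha y}d\alpha+\tfrac23\log(1+e^y)\le e^{y/3}.$$
The left side is convex, with slope less than $2/3$. Its values at $\log2.4$ and $2.5$ are less than $1.33$ and $2.05$, respectively. Between these points it therefore lies below the tangent $e^{1/3}(2+y)/3$ to the right side. For $y\ge2.5$ the right side has slope greater than $2/3$. This proves (5.3).

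Let $d=\delta/U>0$, and let $g$ be a finite matrix over $\mathcal D(N)$ with $\|g\|_2=1$. Define $w\ge0$ by $w(1+w)=\kappa g^*g$, where $\kappa$ is chosen so that $\|w\|_2=d$. Consider
$$F(\zeta)=(C+T)^{\zeta/2}\big(C^{-\zeta/2}g(1+w)^{-\zeta/2}\big).$$
Its norm is $1$ on ${\rm Re}\,\zeta=0$. On ${\rm Re}\,\zeta=1$ we have
$$\|F(\zeta)\|_2^2\le\|g(1+w)^{-1/2}\|_2^2+d\,\|g(1+w)^{-1/2}\|_4^2=\Big(1-\frac{d^2}\kappa\Big)+\frac{d^2}\kappa=1 .$$
Apply the three lines theorem and differentiate at $0$. This yields
$$\langle g,(\log(C+T)-\log C)g\rangle\le\langle g,\log(1+w^R)g\rangle .$$

By Lemma 2.1, $((w^R)^\alpha+\varepsilon)^{-1}\ge(d^\alpha e^{\omega(\alpha)H}+\varepsilon)^{-1}$. Integrate this against the measure in $\alpha$ which defines $Q$, take inverses, and let $\varepsilon\downarrow0$. In view of (5.3), we get $\log(1+w^R)\le G_d(H)$. This proves (5.1) on a form core.

In the situation of (5.2), we have $\|T(1-P)\|\le\delta$. Therefore $PTP+(1-P)T(1-P)\le T+\delta$, and it suffices to apply (5.1) to $C+\delta$. $\square$

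**Lemma 5.2.** *Put $v(h)=\frac23(3^h-1)$ and $\ell(v)=\log\frac{41(1+v)}{41+v}$. For $h\ge0$ and $0\le d\le1/192$,*
$$\ell(v(h))+G_d(h+1)\le h+\tfrac92d .$$

*Proof.* Let first $h\le2$. Since $G_d(h+1)\le\frac92d\,3^h$, we have
$$\ell(v)+G_d(h+1)-\tfrac92d\le\log(1+v)+\big(\tfrac9{256}-\tfrac1{47}\big)v .$$
The right side is convex in $h$, vanishes at $0$, and is less than $1.93$ at $h=2$. This settles the first range.

For $\alpha\le2/3$ we have $\omega(\alpha)\le\alpha+0.09\alpha^3\le1.04\alpha$. Let $2\le h\le9$, and let $\widetilde G_d\ge G_d$ be obtained by replacing $\omega(\alpha)$ by $1.04\alpha$ in the integral. Explicitly,
$$\widetilde G:=\widetilde G_{1/192}(h+1)=\Big(\frac{1-e^{-2y/3}}y+\frac{128}{3^{h+1}}\Big)^{-1},\qquad y=1.04(h+1)-\log192 .$$
Since $\widetilde G_d/d$ decreases in $d$, we have $\partial_d\widetilde G_d\ge\frac23\,3^{-h-1}(192\widetilde G)^2$. This lower bound is log-concave in $h$ and exceeds $11$ at $h=2$ and $h=9$. Thus $\widetilde G_d-\frac92d$ increases in $d$. It remains to show that
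$$F(h):=h+\tfrac3{128}-\ell(v(h))-\widetilde G\ge0 .$$
In the following table, $F$ is rounded down and $\widetilde G$ is rounded up.

| $h$ | 2 | 2.5 | 3 | 3.5 | 4 | 4.5 | 5 | 5.5 |
|---|---|---|---|---|---|---|---|---|
| $F$ | .139 | .109 | .077 | .049 | .032 | .025 | .025 | .029 |
| $\widetilde G$ | .17 | .26 | .40 | .58 | .83 | 1.14 | 1.51 | 1.92 |

| $h$ | 6 | 6.5 | 7 | 7.5 | 8 | 8.5 | 9 |
|---|---|---|---|---|---|---|---|
| $F$ | .033 | .038 | .043 | .048 | .053 | .056 | .058 |
| $\widetilde G$ | 2.36 | 2.82 | 3.30 | 3.78 | 4.27 | 4.76 | 5.26 |

The function $1/\widetilde G$ is a mixture of exponentials $e^{-\lambda h}$ with $0\le\lambda\le\log3$. If $m$ is the mean of $\lambda$ in this mixture, then
$$\widetilde G''=\widetilde G\,(m^2-{\rm Var}\,\lambda)\ge\widetilde G\,(2m^2-m\log3)\ge-0.151\,\widetilde G .$$
Moreover, $(\ell\circ v)''\ge-\frac14\log^23\ge-0.302$. Between consecutive nodes, $F$ is therefore at least its smaller endpoint value minus $(0.302+0.151\widetilde G)/32$, with $\widetilde G$ taken at the right node. This number is positive on each interval.

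Finally, let $h\ge9$ and put $y=h+1-\log192>4.74$. Then $h-\ell(v(h))\ge h-\log41\ge y+0.54$, while
$$\frac1{G_d(h+1)}\ge\int_0^{2/3}e^{-\alpha y}\big(1-0.09(h+1)\alpha^3\big)d\alpha\ge\frac{1-\epsilon(y)}y,$$
where $\epsilon(y)=e^{-2y/3}+0.54(y+5.26)/y^3$. The function $(y+0.54)\epsilon(y)$ decreases in this range and is less than $0.5$ at $4.74$. Hence $G_d(h+1)\le y+0.54$. $\square$

**Definition 5.3.** Consider $V_j\otimes L^2(B)\otimes\overline V_k$, and let $H_l$ be the generator acting on its letter $l$. A *potential of size $\delta$* at a letter is an operator of the following kind.

(1) At a letter of $V_j$ from the factor $N$, it is $Pw^LP$. Here $w\ge0$ belongs to $N\bar\otimes\mathcal B(K)$, the space $K$ is the tensor product of the letter spaces to the left, and $\|w\|_2\le\delta$.

(2) At a letter of $\overline V_k$, it is the mirror image of (1).

(3) At letter $0$, it is $w^L+w'^R$, with positive $w\in B\bar\otimes\mathcal B(V_j)$ and $w'\in B$. Here $\|w\|_2+\|w'\|_2\le\delta$, and $w'=0$ unless $k=0$.

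We say that $S$ has *bounds* $(\gamma,\sigma,(\delta_l))$, all nonnegative, if
$$S\le\gamma+\sum_lT_l\qquad\text{and}\qquad S\le\sigma+\sum_l\kappa_l\delta_l\,(3^{H_l-1}-1)$$
for some potentials $T_l$ of sizes $\delta_l$ and some $0\le\kappa_l\le3.2$.

Bounds are additive, and $\sigma$ may always be increased. A constant $\gamma$ has bounds $(\gamma,\gamma,0)$. By Lemma 2.1, a potential of size $\delta$ has bounds $(0,3\delta,\delta)$.

**Proposition 5.4.** *Let $S$ be positive and invertible, with bounds satisfying*
$$4.8\,\delta_l\le\sigma\ \text{ for all } l,\qquad\gamma+5.5\sum_l\delta_l\le\Gamma\sigma. \tag{5.4}$$
*Then, as forms on vectors centered in every letter,*
$$\log S\le\sum_l(H_l-1)+\log\sigma+\varepsilon_\Gamma,\qquad\varepsilon_\Gamma=\frac\Gamma{40}-\log\frac{41}{40}.$$
*In particular, $\varepsilon_{2.125}<0.0285$ and $\varepsilon_{2.35}<0.0341$.*

*Proof.* We may assume that $\sigma=1$. Write $\log S=\log\frac S{S+40}+\log(S+40)$. Both functions are operator monotone. Since $\kappa_l\delta_l\le2/3$ and $\ell$ is subadditive, the first term is at most $-\log41+\sum_l\ell(v(H_l-1))$ on centered vectors.

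In the second term, replace $S$ by $\gamma+\sum T_l$ and remove the potentials one at a time. Start at letter $0$, using (5.1), and proceed outwards on each side, using (5.2). At each step, the remaining potentials on the same side act only on letters further out, so they can be included in $C$. Those on the other side commute with all operators involved and are treated as constants by the spectral theorem. We get
$$\log(S+40)\le\log\Big(40+\gamma+\sum_l\delta_l\Big)+\sum_lG_{\delta_l/40}(H_l).$$
Add the two estimates and apply Lemma 5.2. $\square$

## 6. Block diagonal majorants

*Normalization*

Let $\xi_n^A$ and $\xi_n^B$ be the $L^2$-norms of the components of $x$ of length $n$ which end in $A$ and in $B$, respectively. They are equal for even $n$, since $x=x^*$. Put
$$s=\|x_0\|_2,\qquad\beta=\|b\|_2,\qquad\rho^2=s^2+\beta^2,$$
$$a=\sqrt2\,\xi_2^A,\qquad p=\xi_3^A,\qquad q=\xi_3^B,\qquad z=\|\eta\|_2^2=a^2+p^2+q^2+r^2 .$$
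Thus $r$ is the norm of the part of length at least four. Interchanging $A$ and $B$ if necessary, we assume that $q\le p$.

Since (2.1) is homogeneous, we may also rescale $x$ so that
$$\Phi(\|x\|_2)-\Phi(\rho)=z/2. \tag{6.1}$$
If $z=0$, we take $\rho=1$.

**Lemma 6.1.** *We have $\rho\le1-z/4-z^2/96$ and $\rho^2+z/e\le1$. In particular, $z\le e$ and*
$$\lambda\rho+\lambda'\sqrt z\le(\lambda^2+e\lambda'^2)^{1/2}. \tag{6.2}$$

*Proof.* Condition (6.1) says that $I(\rho^2,\rho^2+z)=1$. Superadditivity of $I$ gives the second inequality.

It also says that $u\log u$ has mean zero on $[\rho,\|x\|_2]=[m-d,m+d]$. The fourth derivative of this function is positive, so $m\log m+d^2/(6m)\le0$. Hence $m\le1-d^2/6$. Since $z=4md\le4d$, the first inequality follows. $\square$

*Words of length one*

For even $j$, the element $x_0$ acts by multiplication on $V_j\oplus V_{j+1}=L^2(A)\otimes V_j$. With $m=\tau(x)$, we have
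$$x_0\le s\oplus T_A,\qquad T_A=Px_0P+\frac{|x_0-m\rangle\langle x_0-m|}{s-m},$$
where the last term is omitted if $s=m$. That term has norm at most $2s$. Taking the Schur complement in $x_0\le s3^H$ gives $T_A\le s3^H$. Thus $T_A$ has bounds $(2s,3s,s)$.

For odd $j$, the element $b$ acts on $V_j\oplus V_{j+1}$ by multiplication, with off-diagonal blocks scaled by $\sqrt t$. This operator is at most
$$\tfrac23t\beta^2\oplus T_B,\qquad T_B=PbP+\tfrac32\beta^{-2}|b\rangle\langle b| ,$$
where $T_B=0$ if $b=0$. Apply Lemma 2.1 to $b+\frac34-\frac13\beta^2$ and take the Schur complement again. This shows that $T_B$ has bounds $(\frac32,\ \frac32+\frac43\beta^2,\ \frac34+\frac13\beta^2)$.

Lemma 2.1 applied to $b+\beta/\sqrt8$ shows that $(\mu+b)^R$ has bounds $(\mu,\ \mu+\sqrt8\beta,\ \beta)$, with $\kappa_0=9/\sqrt8<3.2$.

*Longer words*

We now consider the terms of $X_t$ and of $D$ which come from $\eta$. Fix a homogeneous component and, in case (b) of Definition 3.1, the index $i$. The *size* of the resulting term is the norm of the component times its power of $t$. It bounds the operator norm in case (a), and the $L^2$-norm of the multiplier in case (b).

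Let $T:V_k\to V_j$, $j>k$, have size $\xi$, and let $\kappa>0$. Then
$$T+T^*\le(\text{a term of size }\xi^2/\kappa\text{ on }V_k)\oplus(\text{a term of size }\kappa\text{ on }V_j).$$
In case (a) the new terms are constants. In case (b) they are potentials at the multiplied letter. This follows from $w+w^*\le\lambda^{-1}|w|\oplus\lambda|w^*|$, applied before centering. For a term from a level to itself, we replace the multiplier by its absolute value.

Put $R_j=2^{j-2}$. The table lists all terms which connect a level $j\ge2$ with level $0$ or $1$, together with our choice of $\kappa$.

| levels | type | size at most | $\kappa$ |
|---|---|---|---|
| $0\to j$ | creation | $\sqrt t\,\xi_j^A$ | $3.5R_j$ |
| $1\to j$, $j\ge3$ | creation | $\sqrt t\,\xi_{j-1}^B$ | $1.5R_j$ |
| $1\to j$ | at letter 1 | $\sqrt t\,\xi_j^A$ | $\frac43R_j$ |
| $1\to j$ | at letter 0 | $\sqrt t\,\xi_{j+2}^A$ | $\frac43R_j$ |

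The four rows leave on the lower level terms of total sizes $tu_0$, $tu_C$, $tu_A$, $tu_B$, where
$$u_0=\sum_{n\ge2}\frac{(\xi_n^A)^2}{3.5R_n},\quad u_C=\sum_{n\ge2}\frac{(\xi_n^B)^2}{3R_n},\quad u_A=\sum_{n\ge2}\frac{3(\xi_n^A)^2}{4R_n},\quad u_B=\sum_{n\ge4}\frac{3(\xi_n^A)^2}{R_n}.$$
Comparing coefficients for each $n$, we find
$$\begin{gathered}u_0\le z/7,\qquad u_A\le3z/8,\qquad u_B\le3r^2/8,\\ u_0+3u_A+u_C+3u_B\le1.44(z-r^2)+1.8r^2,\\ 3.2u_A+u_C+1.6u_B\le1.37z,\qquad3.2u_A+u_C+4.8u_B\le2.15z.\end{gathered}\tag{6.3}$$
The only term from level $1$ to itself is at letter $0$ and has size $p$.

For $j>k\ge2$ we take $\kappa=2^{j-k}\xi$. Thus every term of size $\xi$ from $V_k$ to $V_j$, where $j,k\ge2$ are in either order, leaves a term of size $2^{k-j}\xi$ on $V_k$. Let $\Lambda_k$ be the total contribution of these terms to the bound $\sigma$ on level $k$.

**Lemma 6.2.** *We have $\Lambda_k\le9.5R_k\sqrt z$, and*
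$$\Lambda_2\le1.24a+p/8+\sqrt t\,(3.75q+4.54r),\qquad\Lambda_3\le5.49a+3.75p+q/8+9.9\sqrt t\,r .$$
*The potentials counted in $\Lambda_k$ have total size at most $1.155R_k\sqrt z$ at each letter.*

*Proof.* A term of type (b) and length $n$ which annihilates $i$ letters, $0\le i\le\min(k,n-1)$, maps $V_k$ to $V_j$ with $j=k+n-1-2i$. For fixed $i$, different $j$ correspond to different $n$. Since $\sum_{j\ge2}4^{k-j}=\frac43R_k^2$, the last assertion follows from the Cauchy–Schwarz inequality.

Let $m_{k,n}=\sum_i2^{k-j}$, where the sum is restricted to $j\ge2$. The exponents have the parity of $n-1$ and do not exceed $\min(n-1,\,k-2,\,2k+1-n)$. Hence $\sum_nm_{k,n}^2\le\frac{16}9\cdot\frac{25}6R_k^2$, and the terms of type (b) contribute at most $8.17R_k\sqrt z$. Creations contribute at most $0.29\sqrt z$. Annihilations occur only for $k\ge4$ and contribute at most $1.16R_k\sqrt z$. This gives the general bound.

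For the first two levels, the values for $n=2,3,4,\dots$ are
$$m_{2,n}=\tfrac12,\ \tfrac54,\ \tfrac58,\ \text{then }\tfrac{21}{16}2^{5-n};\qquad m_{3,n}=\tfrac52,\ \tfrac54,\ \tfrac{21}8,\ \tfrac{21}{16},\ \text{then }\tfrac{85}{32}2^{6-n}.$$
We have $\Lambda_2\le\sum_n(3m_{2,n}\xi_n^B+2^{-n}\xi_n^A)$ and $\Lambda_3\le\sum_n(3m_{3,n}\xi_n^A+2^{-n}\xi_n^B)$. Words with at least two letters from $B$ carry an additional factor of at most $\sqrt t$. The Cauchy–Schwarz inequality for $n\ge4$ completes the proof. $\square$

*The majorants*

Adding all these estimates, we obtain
$$X_t\le\mu\oplus\bigoplus_{j\ge1}Z_j,\qquad D\le\bigoplus_{j\ge1}D_j,\qquad\mu=s+tu_0 ,$$
where $D_j$ is a potential at letter $0$. Put $W_j=Z_j+D_j$. As the bounds $\sigma$ for $W_j$ and $Z_j$ we use the following numbers $Y_j$ and $Y_j'$. With $\hat s=\max(s,0.26)$, let
$$Y_1'=3.2\hat s+t\big(\tfrac23\beta^2+3.2u_A+u_C\big),\qquad Y_1=Y_1'+3.3p+4.8tu_B,$$
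and for $j\ge2$ let
$$Y_j=Y_j'=13R_j+\Lambda_j+\begin{cases}s+\frac43\beta^2,&j=2,\\ 3s+\frac23t\beta^2,&j\text{ odd},\\ s+\frac32+\frac43\beta^2,&j\ge4\text{ even}.\end{cases}$$

For $j,k\ge1$, define
$$S_{jk}=\tfrac13(W_j^L+2Z_k^R),\qquad\sigma_{jk}=\tfrac13(Y_j+2Y_k').$$
For $j\ge2$, define
$$S_{j0}=0.8f^R+0.4W_j^L,\qquad\sigma_{j0}=0.8(\mu+\sqrt8\beta)+0.4Y_j .$$
Finally, let $S_{10}=\frac12(f^R+W_1^L)$ and
$$2\sigma_{10}=M(t)+\max\big(3\tilde p+1.44t(z-r^2),\ 4.8p\big)+1.8tr^2,$$
where $\tilde p=\max(p,0.12z)$ and $M(t)=\max\big(4s+\sqrt8\beta+\frac23t\beta^2,\ 4.8\rho\big)$.

**Lemma 6.3.** *Each $S_{jk}$ has bounds with $\sigma=\sigma_{jk}$ which satisfy (5.4). One can take $\Gamma=2.125$ for $S_{10}$, and $\Gamma=2.35$ otherwise.*

*Proof.* On level $1$ we have
$$\gamma=2s+t(\tfrac23\beta^2+u_C),\qquad\delta_1=s+tu_A,\qquad\delta_0=p+tu_B .$$
Addition of bounds gives for $2S_{10}$ the value
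$$\sigma=4s+\sqrt8\beta+3p+t\big(\tfrac23\beta^2+u_0+3u_A+u_C+3u_B\big).$$
This value satisfies the second condition in (5.4) with $\Gamma=2.125$, coefficient by coefficient. By (6.3), the number $2\sigma_{10}$ dominates it. It also dominates $4.8(s+tu_A)$ and $4.8(\beta+p+tu_B)$. This settles $S_{10}$.

The second condition with $\Gamma=2.35$ is additive. It holds for $f$ and for level $1$ by inspection. On a level $j\ge2$, only $T_A$ or $T_B$ can violate it, and by less than $4$. The constant $3.5R_j$ leaves a surplus of at least $1.35\cdot3.5$, which compensates for this.

It remains to check the first condition. On a level $j\ge2$, let $\lambda_l$ be the size at letter $l$ counted in $\Lambda_j$. Then $\delta_l\le\frac43R_j+\lambda_l$ and $Y_j\ge13R_j+3\lambda_l$. By Lemma 6.2 and (6.2),
$$Y_j-4.8\delta_l\ge(6.6-2.08\sqrt z)R_j\ge4\rho .$$
This handles all letters on these levels. It includes the extra potential from $f$ in $S_{j0}$, because $0.8(4.8-\sqrt8)\beta\le1.6\rho$.

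If exactly one of $j,k\ge1$ equals $1$, then $\sigma_{jk}\ge13/3$, while the sizes in $S_{jk}$ coming from level $1$ are less than $0.9$. Finally,
$$\sigma_{11}=3.2\hat s+1.1p+t\big(\tfrac23\beta^2+3.2u_A+u_C+1.6u_B\big).$$
This dominates $3.2\delta_1$. It also dominates $1.6\delta_0$, since $0.5p\le0.5\sqrt e<3.2\hat s$. $\square$

## 7. The tensorization theorem

**Proposition 7.1.** *Every positive invertible polynomial $x\in A*B$ satisfies (2.1).*

*Proof.* Apply Theorem 3.2 and Proposition 4.1 with the majorants of Section 6. Inequality (2.1) in the two factors gives
$$\tau\Phi(x_0)\le\Phi(s)+\langle x_0,Hx_0\rangle,$$
$$\tau\Phi(f)-\Phi(\mu)\le\langle b,Hb\rangle+\Phi(\rho)-\Phi(s)+tu_0\beta^2/\rho .$$
In the second line we used that $\Phi(\sqrt{\mu^2+\beta^2})-\Phi(\mu)$ has derivative $\mu\log(1+\beta^2/\mu^2)\le\beta^2/\rho$ for $\mu\ge s$.

By operator monotonicity and (2.2), the logarithms in Proposition 4.1 are dominated by the direct sums of the operators $\log S_{jk}$. We estimate these by Proposition 5.4 and Lemma 6.3. Put $\sigma_{0j}=\sigma_{j0}$, which accounts for the factor $2$ in front of $g$.

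A component of $\eta$ with $\nu$ letters from $B$ occurs in $\nu$ blocks, each with weight $t^{\nu-1}$. After integration, the terms $\sum_lH_l$ therefore add up to exactly $\langle\eta,H\eta\rangle$. Taking (6.1) into account, we arrive at
$$\tau\Phi(x)-\Phi(\|x\|_2)-\langle x,Hx\rangle\le\sum_y\|y\|_2^2\,E(y). \tag{7.1}$$
Here $y$ runs over the homogeneous components of $\eta$, and the two components of each even length are taken together. If $y$ has length $n$, then
$$E(y)=\overline{\log\sigma_{jk}}-(n-1)+\varepsilon_\Gamma+e_y\beta^2/\rho .$$
The bar denotes the average over the blocks of $y$, and over $t$ with density $\nu t^{\nu-1}$. The coefficient $e_y$ comes from $u_0$. It equals $1/14$ for the components of norms $a$ and $p$, vanishes for that of norm $q$, and is at most $1/56$ for $n\ge4$.

We denote the first three values of $E$ by $E_a,E_p,E_q$. Below we use Jensen's inequality and the elementary bound
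$$c_1s+c_2\beta+c_3\beta^2/\rho\le\Big(\lambda+\frac{c_1^2}{4\lambda}+\frac{c_2^2}{4(\lambda-c_3)}\Big)\rho,\qquad\lambda>c_3\ge0. \tag{7.2}$$
We also use $\beta^2\le\beta^2/\rho$ and
$$\hat s+0.176\beta^2/\rho\le1-z/4. \tag{7.3}$$
To see (7.3), note that its left side is at most $\max(\rho,\ 0.26+0.176\rho)$, and that $1-z/4\ge\max(\rho,0.32)$.

*Length two.* Here $\nu=1$. By convexity, $\int_0^1M\,dt\le\frac12(M(0)+M(1))$. According to where the two maxima are attained, $\int_0^1M\,dt+2e\beta^2/(14\rho)$ is bounded by one of the numbers
$$4s+\sqrt8\beta+0.723\beta^2/\rho,\qquad2.4\rho+2s+\sqrt2\beta+0.723\beta^2/\rho,\qquad5.19\rho .$$
All three are at most $5.2\rho$. For the first two, use (7.2) with $\lambda=2.78$ and $\lambda=1.56$, respectively.

Suppose that $a>0$. The integral of the second maximum in $2\sigma_{10}$ is at most
$$3\tilde p+0.72(z-r^2)+\frac{(1.8p)^2}{2.88(z-r^2)} .$$
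Using $\log\sigma-1\le\sigma/e-1$ and Lemma 6.1, we get
$$E_a\le-0.015-0.1066z-0.00996z^2+0.552\tilde p+0.0332r^2+\frac{0.207p^2}{z-r^2}.$$
The first three terms add up to at most $-0.131z$. For both possible values of $\tilde p$, we have $0.552\tilde p-0.131z\le0.582p^2/z$.

If $z=0$, the right side of (7.1) vanishes. Otherwise put $w=p^2/z$ and $w'=q^2/z$. Since $a^2/(z-r^2)\le1-w-w'$ when $a>0$, we obtain in all cases
$$a^2E_a\le0.789\,p^2(1-w-w')+0.091r^2. \tag{7.4}$$

*Length three.* The component of norm $p$ occurs only in the block $(1,1)$, and
$$\overline\sigma_{11}\le3.2\hat s+\beta^2/3+1.1p+0.685z .$$
The tangent to the logarithm at $3.2$ gives
$$E_p\le-1.802+\hat s+0.176\beta^2/\rho+0.344p+0.2141z. \tag{7.5}$$
By (7.3) and $0.344p\le0.789w+0.0375z$, this implies
$$E_p+0.789(1-w)\le0. \tag{7.6}$$

The component of norm $q$ occurs in the blocks $(2,0)$ and $(0,2)$. For the density $2t$, the means of $t$ and $\sqrt t$ are $2/3$ and $4/5$. Since $q\le p$, Lemma 6.2 gives
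$$\overline\sigma_{20}\le5.2+1.2s+2.263\beta+0.5334\beta^2+0.0762z+0.496\sqrt z+1.25p+1.453r .$$
The tangent at $7$ gives $E_q\le E_q^*$, where
$$E_q^*=-0.277+0.1715s+0.3233\beta+0.0762\beta^2+0.011z+0.071\sqrt z+0.179p+0.208r .$$

We claim that
$$\hat s+0.1715s+0.3233\beta+0.253\beta^2/\rho\le1.244(1-z/4).$$
If $\hat s=s$, this follows from (7.2) with $\lambda=0.645$. Otherwise, (7.2) with $\lambda=0.417$ bounds the left side by $0.26+0.6\rho$. In that case use $\rho\le0.175+\rho^2/0.7$ and $\rho^2\le1-z/e$. Together with (7.5), the claim yields
$$E_p+E_q^*\le-0.835-0.0859z+0.071\sqrt z+0.523p+0.208r .$$
Now use the three inequalities
$$0.208rw\le0.1r^2/z+0.295w^2,\qquad0.523p\le1.283w+0.0533z,\qquad0.071\sqrt z\le0.0326z+0.039 .$$
They give
$$w\big(E_p+E_q^*+0.789(1-2w)\big)\le0.1r^2/z. \tag{7.7}$$

*Length four.* The blocks are $(3,0),(0,3),(2,1),(1,2)$, and the density is $2t$. By Lemma 6.2, (6.2), (6.3) and (7.3),
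$$\overline\sigma_{30}\le10.4+0.0762z+3.2\rho+4.14\sqrt z\le18.15,$$
$$\overline Y_2\le13+1.53\rho+4.88\sqrt z\le21.2,$$
$$\overline\sigma_{11}\le3.2(1-z/4)+1.1p+0.914z\le5.33 .$$
Since $\sigma_{21}+\sigma_{12}=Y_2+\sigma_{11}$, we get
$$E\le\tfrac12\log(18.15\cdot13.27)-3+0.052<-0.2 .$$

*Length at least five.* Lemma 6.2 and (6.3) give $Y_j\le7.4\cdot2^j$ for all $j\ge1$. Also, $\mu+\sqrt8\beta\le3\rho+z/7\le3$. Consequently,
$$\sigma_{j0}\le2.4+2.96\cdot2^j\quad(j\ge2),\qquad\tfrac12(\sigma_{jk}+\sigma_{kj})\le3.7(2^j+2^k)\quad(j,k\ge1).$$
The two components of length five occur in the blocks $(3,1),(1,3)$ and $(4,0),(2,2),(0,4)$, respectively. Their values of $E$ are at most
$$\log37-4+0.052\qquad\text{and}\qquad\tfrac13\log(49.8^2\cdot29.6)-4+0.052 .$$
For $n\ge6$, both bounds on $\sigma$ are at most $0.66e^{n-1}$. Thus $E<-0.2$ in all these cases.

*Conclusion.* By (7.4), the right side of (7.1), divided by $z$, is at most
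$$0.789w(1-w-w')+wE_p+w'E_q^*-0.1r^2/z .$$
With the other numbers fixed, this is an affine function of $w'$. It is nonpositive at $w'=0$ by (7.6), and at $w'=w$ by (7.7). Since $0\le w'\le w$, the proof is complete. $\square$

**Theorem 7.2.** (Free tensorization) *Let $e^{-tL_i}$ be any family of symmetric Markov semigroups on tracial von Neumann algebras $N_i$. Then*
$$c\big(\ast_iL_i\big)=\sup_ic(L_i).$$
*Consequently, if $c=\sup_ic(L_i)<\infty$ and $1<p_1\le p_2<\infty$, the free product semigroup is a contraction from $L^{p_1}$ to $L^{p_2}$ for*
$$t\ge\frac c4\log\frac{p_2-1}{p_1-1}.$$

*Proof.* Restriction to the factors shows that $c(\ast_iL_i)\ge\sup_ic(L_i)$. For the converse, take any finite $c>0$ which dominates all $c(L_i)$, and put $H_i=cL_i/2$.

Consider two factors first. Let $x$ be a positive element of $\mathcal D(N_1*N_2)$, and choose self-adjoint polynomials $x_n\to x$ in the form norm. Choose polynomial functions $\varphi_n$ such that on $[-\|x_n\|,\|x_n\|]$,
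$$\varphi_n>0,\qquad|\varphi_n'|\le1,\qquad|\varphi_n(u)-\max(u,0)|\le1/n .$$
Then $\varphi_n(x_n)$ are positive invertible polynomials converging to $x$ in $L^2$. By (F1), their energies do not exceed those of $x_n$. Since $\Phi$ is continuous and bounded below, $\tau\Phi$ is lower semicontinuous along this sequence. Proposition 7.1 therefore gives (2.1) for $x$.

The factors in Proposition 7.1 were arbitrary, so induction covers all finite families. For an infinite family, each polynomial involves finitely many factors, and the same approximation applies. The last assertion is (F2). $\square$

*Example 1.* Let $G$ be a free product of finite abelian groups whose largest order is $n\ge3$, and let $L$ multiply each group element by the length of its reduced word. On a factor of order $n$, this is the generator $1-\tau$ of the complete graph. Its constant is $n\log(n-1)/(n-2)$ [Di-SC], which increases with $n$. Hence
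$$c(L)=\frac{n\log(n-1)}{n-2},$$
whatever the number of factors.

*Example 2.* The Poisson semigroup on the circle has constant $2$ [We]. Theorem 7.2 thus contains the sharp inequality on free groups [Y1]. In the same way, it recovers the theorem of [JPPPR] from the inequalities for single factors in [C-L] and [Bi].

*Remark.* Theorem 7.2 concerns the whole family of hypercontractive estimates equivalent to (2.1). We make no assertion about free products of individual maps which are contractive for just one pair of exponents, or about non-tracial states.
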